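# The Weyl–Schanuel law for GL(n), for every conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Brumley and Milićević on the number of cuspidal automorphic representations of $\mathrm{GL}_n$ of bounded analytic conductor, for every $n$ and every number field. More generally, for the conductor attached to any faithful representation of the dual group, we prove an asymptotic $CQ^a(\log Q)^{b-1}$ and determine $a$ and $b$. The main tool is an upper bound for the cuspidal spectrum that is uniform at all places.

## 1. Introduction

Let $F$ be a number field with ring of integers $\mathcal O$, and let $G=\mathrm{GL}_n$. Let $A\cong\mathbb R_{>0}$ be the group of positive scalars, embedded diagonally at the archimedean places, and put $X=AG(F)\backslash G(\mathbb A)$. The *universal family* $\mathfrak F$ is the set of cuspidal representations in $L^2(X)$.

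For an algebraic representation $(r,V)$ of $\mathrm{GL}_n(\mathbb C)$, put
$$c(\pi)=\prod_v c(r\circ\phi_{\pi_v}),\qquad N_r(Q)=\#\{\pi\in\mathfrak F:\ c(\pi)\le Q\}.$$
Here $\phi_{\pi_v}$ is the Langlands parameter. The local factors are the norms of the Artin conductors at finite places and the Iwaniec–Sarnak conductors at infinite places. Any of the usual archimedean normalizations is allowed (§2.2). Sarnak, Shin and Templier [SST] asked for the asymptotics of such counting functions on reductive groups.

### Previous results

- Brooks and Petrow [BP] treated the norm one tori of imaginary quadratic fields. Petrow [Pe] then treated all tori and all $r$.
- Lesesvre [Le] treated quaternion algebras, and [BLM] obtains a power saving for $\mathrm{GL}_2/\mathbb Q$. Both use the standard representation.
- Brumley and Milićević [BM] conjectured an asymptotic for $\mathrm{GL}_n$ with the standard representation, the *Weyl–Schanuel law*. They proved it for $n\le2$. For $n\ge3$ they counted the subfamily that is spherical at infinity, and reduced the full law to an unproved trace formula estimate.

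For the full family with $n\ge3$, the best published upper bound I know is $O(Q^{2n+\varepsilon})$ [BTZ]. I know of no result for general $r$ on a nonabelian group.

### New results

At finite places give $K_v=G(\mathcal O_v)$ volume one. Throughout, $S$ is a finite set of places containing the archimedean ones. Let $\mu_v$ and $\mu_S$ be the Plancherel measures of $G(F_v)$ and $G(F_S)/A$.

**Theorem 1.** *Let $r$ be the standard representation. For every $n$ and $F$,*
$$N_r(Q)\sim\frac{\operatorname{vol}(X)}{n+1}\,\frac{\operatorname{Res}_{s=1}\zeta_F(s)}{\zeta_F(n+1)^{n+1}}\left(\int c(\pi_\infty)^{-n-1}\,d\mu_\infty\right)Q^{n+1}.$$
*For every $S$, the components $\pi_S$ of these representations equidistribute for the probability measure proportional to $c(\pi_S)^{-n-1}d\mu_S$.*

The first assertion is Conjecture 1 of [BM]. The limit measure in the second is the one predicted in [BM, §2].

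**Theorem 2.** *Let $r$ be faithful. There are a rational number $a>0$, an integer $b\ge1$ and a constant $C_r>0$ such that*
$$N_r(Q)\sim C_r\,Q^a(\log Q)^{b-1}.$$
*The Euler product $\prod_{v<\infty}\int c(\pi_v)^{-s}d\mu_v$ has abscissa of convergence $a$ and a pole of order $b$ there. Both numbers are given by the finite combinatorial recipe of §6.2. If $r$ is not faithful, then $N_r(Q)$ is infinite for large $Q$.*

The proof reveals two regimes. In the first, the count is governed by Plancherel measure. In the second, the twists of each single cusp form make up a positive proportion of the family. We do not obtain error terms.

Both theorems rest on the following bound. The notation is defined in §§2–3. Roughly, a *cell* $B$ is a unit box of archimedean parameters, $\beta(\nu_B)$ is the usual majorant of its Plancherel measure, and $L_\sigma$ is the level of $\sigma$ up to twist.

**Theorem 3.** *There is $\eta>0$ such that, for every irreducible smooth representation $\sigma$ of $G(\widehat{\mathcal O})$ and every cell $B$,*
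$$\sum_{\pi\in\mathfrak F,\ \pi_\infty\in B}[\pi_f:\sigma]\ \ll_{F,n}\ \dim\sigma\cdot\beta(\nu_B)\left(1+L_\sigma^{-\eta}\log^{n-1}(2+\|\nu_B\|)\right).$$

No sphericity, temperedness or regularity is assumed. This bound lets us use dominated convergence at infinity, so we need Arthur's trace formula only for fixed archimedean test functions. There we follow the method of Finis, Lapid and Müller [FLM2, FL2], with congruence subgroups replaced by arbitrary representations $\sigma$. Schneider–Zink types then reduce the count to a sum over inertial types, which is evaluated in §6.

## 2. Preliminaries

From now on $r$ is faithful. Implied constants may depend on $F,n,r,S$. The letters $\eta$ and $C$ denote small and large positive constants that may change from line to line. We write $K_v$ for the standard maximal compact subgroup, $K^S=\prod_{v\notin S}K_v$ and $K_f=G(\widehat{\mathcal O})$. At a finite place, $q$ and $p$ are the size and characteristic of the residue field. Multiplicities are written $[\pi:\sigma]$.

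### 2.1. Parameters

Cuspidal representations have multiplicity one and generic local components. A generic irreducible unitary representation of $G(F_v)$ is fully induced from $\bigotimes_i\varrho_i|\det|^{\lambda_i}$, where the $\varrho_i$ are discrete series and $|\Re\lambda_i|<1/2$ [Ta, Vo].

Let $\Theta_v$ be the set of Langlands parameters of such inducing data, with $|\Re\lambda_i|\le1/2$, that are isomorphic to their Hermitian duals. The coordinates $\lambda$ make it a locally compact space. It is a disjoint union of open *components*, each obtained by fixing the $\varrho_i$. Let $\Theta_S\subset\prod_{v\in S}\Theta_v$ be the subset on which the central character is trivial on $A$.

At a finite place, a *cell* is a component. At an archimedean place, we cut each component into cells by requiring $\Im\lambda$ to lie in a cube of a unit grid. The cells of $\Theta_S$ are its nonempty intersections with products of cells.

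Let $\mathcal H_S$ be the space of bi-$K_S$-finite functions in $C_c^\infty(G(F_S)/A)$. For $f\in\mathcal H_S$, let $\hat f(\theta)$ be its trace on the induced representation with parameter $\theta$. By the trace Paley–Wiener theorems [BDK, CD], the functions $\hat f$ are the Weyl-invariant Paley–Wiener functions of $\lambda$ supported on finitely many components. In particular:

**(PW)** The $\hat f$ form an algebra of rapidly decreasing functions on $\Theta_S$. It separates points, has no common zero, and is closed under complex conjugation.

The last property holds because the parameters in $\Theta_S$ are Hermitian.

### 2.2. Archimedean places

Infinitesimal characters $\nu$ lie in $\mathfrak h_{\mathbb C}^*/W$. Here $(\mathfrak h,W)$ is $(\mathbb R^n,S_n)$ for real $v$, and the square of this for complex $v$. For a tempered representation,
$$\begin{aligned}\nu&=\Big(it_1\pm\tfrac{k_1-1}2,\dots,it_s\pm\tfrac{k_s-1}2,\ it_{s+1},\dots,it_{n-s}\Big),&&k_1\ge\dots\ge k_s\ge2&&(v\text{ real}),\\ \nu&=(it+k/2,\ it-k/2),&&k\in\mathbb Z^n,\ t\in\mathbb R^n&&(v\text{ complex}).\end{aligned}\tag{2.1}$$
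On all of $\Theta_v$ these formulas hold up to $O(1)$. Thus a cell $B$ has an infinitesimal character $\nu_B$, defined up to $W$ and $O(1)$. The Plancherel density is $O(\beta(\nu))$, where
$$\beta(\nu)=\prod_{\alpha>0}(1+|\alpha(\nu)|).$$

Let $\Psi_r$ be the multiset of weights of $r$. The archimedean conductor is continuous on $\Theta_v$ and comparable to $\prod_{\nu'}\prod_{\psi\in\Psi_r}(1+|\psi(\nu')|)$, where $\nu'\in\mathbb C^n$ runs over the one or two components of $\nu$. We use nothing else about it.

Call $c_S:\Theta_S\to\mathbb R_{>0}$ *admissible* if it is continuous and comparable to the product of the local conductors over $S$.

### 2.3. Finite places

A *type* $\tau$ is the isomorphism class of the restriction of an $n$-dimensional Langlands parameter to $I\times\mathrm{SL}_2(\mathbb C)$, where $I$ is the inertia group. Types index the components of $\Theta_v$. We write:

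- $e(\tau)$ for the conductor exponent of $r\circ\tau$, so that $c(\tau)=q^{e(\tau)}$;
- $d(\tau)$ for half the conductor exponent of $\mathrm{Ad}\circ\tau$;
- $m(\tau)$ for the Plancherel measure of the component;
- $\omega_\tau$ for the central character restricted to $\mathcal O_v^\times$.

Only the trivial type has $e(\tau)=0$. Call $\tau$ *scalar* if its image is central, that is, if $d(\tau)=0$.

The Plancherel density of $\mathrm{GL}_n$ is the regularized adjoint $\gamma$-factor at $0$. This is due to Shahidi and Hiraga–Ichino–Ikeda; see [Be, Proposition 2.13.2] and the explicit formulas in [AP]. Concretely, the tempered representations of type $\tau$ are induced from unramified twists $\varrho_i\chi_{ij}$, $1\le j\le n_i$, of inertially inequivalent discrete series $\varrho_i$. Put $z_{ij}=\chi_{ij}(\varpi)^{t_i}$, where $t_i$ is the number of unramified self-twists of $\varrho_i$. With respect to Haar probability measure in $z$, the density is
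$$q^{d(\tau)}\prod_i\frac1{n_i!}\prod_{j\ne j'}|z_{ij}-z_{ij'}|$$
times a bounded number of factors $|1-\zeta q^{-k/2}|^{\pm1}$ with $|\zeta|=1$ and $k\ge1$. Weyl's integration formula gives
$$m(\tau)=q^{d(\tau)}(1+O(q^{-1/2})).\tag{2.2}$$

Write $\tau'\preceq\tau$ if the two types agree on $I$ and the monodromy partitions of $\tau$ dominate those of $\tau'$. If $\tau'\prec\tau$, then $d(\tau')\le d(\tau)-1$, because the nilpotent orbit of $\tau'$ in the centralizer of $I$ has smaller dimension.

Schneider and Zink [SZ] attach to $\tau$ an irreducible representation $\sigma(\tau)$ of $K_v$. We use the following properties [Sh, Theorem 3.7 and §6]. For generic irreducible $\pi$, the multiplicity $[\pi:\sigma(\tau)]$ depends only on the type $\tau'$ of $\pi$. It vanishes unless $\tau'\preceq\tau$, and equals $1$ if $\tau'=\tau$. It is a product of Kostka numbers, hence $O(1)$.

Inverting this unitriangular matrix gives integers $n_{\tau\tau'}=O(1)$ such that, for generic $\pi$,
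$$\mathbf 1_{\pi\text{ has type }\tau}=\sum_{\tau'\preceq\tau}n_{\tau\tau'}[\pi:\sigma(\tau')].\tag{2.3}$$
Since $\int[\pi:\sigma]\,d\mu_v=\dim\sigma$, we also get
$$m(\tau)=\sum_{\tau'\preceq\tau}n_{\tau\tau'}\dim\sigma(\tau'),\qquad\dim\sigma(\tau)=q^{d(\tau)}(1+O(q^{-1/2})).\tag{2.4}$$
The representation $\sigma(\tau)$ has the form $\chi\circ\det$ exactly when $\tau$ is scalar. Indeed, a representation containing $\chi\circ\det$ is a twist of an unramified one.

A *global type* is a family $\tau=(\tau_v)_{v\notin S}$ with almost all $\tau_v$ trivial. We extend $c,m,\omega,\sigma$ multiplicatively.

### 2.4. Twists

Every character of $\widehat{\mathcal O}^\times$ extends to a Hecke character that is trivial on $A$ and whose archimedean part lies in a fixed compact set. To see this, note that $\mathcal O^\times$ is discrete in $F_\infty^\times/A$. Hence a compact set of characters of $F_\infty^\times/A$ restricts onto the whole dual of $\mathcal O^\times$. Choose the archimedean part in this set so that the product character is trivial on $\mathcal O^\times$, and extend over the class group.

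## 3. Characters and kernels

Let $\sigma=\bigotimes\sigma_v$ be an irreducible smooth representation of $K^S$, with character $\chi_\sigma$ and central character $\omega_\sigma$. Let $\ell_v\ge0$ be minimal such that some twist $\sigma_v\otimes\chi\circ\det$ is trivial on the principal congruence subgroup $K_v(\mathfrak p^{\ell_v})$. Put $\mathfrak n=\prod\mathfrak p^{\ell_v}$ and $L=L_\sigma=\mathrm N\mathfrak n$.

**Lemma 3.1.** *For $k\in K^S$, let $\mathfrak d(k)$ be the greatest divisor of $\mathfrak n$ modulo which $k$ is scalar. Then*
$$|\chi_\sigma(k)|\ll L^{-\eta}\,\mathrm N\mathfrak d(k)\dim\sigma.$$

*Proof.* It suffices to prove this at each $v\mid\mathfrak n$ with a uniform constant, since the product of these constants is $O(L^\varepsilon)$. Twist so that $\sigma_v$ has level $\ell=\ell_v$.

For $\ell=1$ we use Gluck's theorem [Gl]: a nonlinear irreducible character $\chi$ of $\mathrm{GL}_n(\mathbb F_q)$ satisfies $|\chi(k)|\ll q^{-1/2}\chi(1)$ for noncentral $k$.

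Let $\ell\ge2$ and $j=\lfloor\ell/2\rfloor\ge\ell/3$. Restrict $\sigma_v$ to the abelian group $K_v(\mathfrak p^{\ell-j})/K_v(\mathfrak p^\ell)$. By Clifford theory, it splits into isotypic spaces of equal dimension, indexed by the conjugates of a matrix $Z\in M_n(\mathcal O_v/\mathfrak p^j)$. This matrix is nonscalar modulo $\mathfrak p$, since otherwise a twist would lower the level.

If $k$ is scalar modulo $\mathfrak p^j$, the trivial bound suffices. Otherwise write $k$ as a scalar plus $\varpi^mY$, with $m<j$ and $Y$ nonscalar modulo $\mathfrak p$. Only the isotypic spaces preserved by $k$ contribute to its trace. Hence
$$\frac{|\chi_{\sigma_v}(k)|}{\dim\sigma_v}\le\operatorname{vol}\{g\in K_v:\ [Y,gZ\operatorname{adj}(g)]\equiv0\bmod\mathfrak p^{j-m}\}.$$
Over $\overline{\mathbb F}_q$, the span of the conjugates of $Z$ contains every off-diagonal matrix unit, so it does not commute with $Y$. Thus some entry of the commutator is a polynomial in $g$, of degree $n$, with a unit coefficient.

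A polynomial $P$ over $\mathcal O_v$ with a unit coefficient satisfies $\operatorname{vol}\{|P|\le\epsilon\}\ll\epsilon^{\eta}$, with constants depending only on the degree and the number of variables. In one variable this follows from $|P(x)|=\prod|x-\alpha|$, the product being over the integral roots. In general, view $P$ as a polynomial in the last variable and induct, separating the points where all its coefficients are at most $\epsilon^{1/2}$.

The volume above is therefore $O(q^{-\eta(j-m)})$, which suffices. ∎

Let $U$ be the unipotent radical of a proper standard parabolic subgroup. Averaging the lemma over $U\cap K^S$ and using the divisor bound gives
$$\dim\sigma^{U\cap K^S}\ll L^{-\eta}\dim\sigma.\tag{3.1}$$

Fix a Siegel set $\mathfrak S$, consisting of elements $x=umyk$. Here $u$ and $m$ range over bounded fundamental domains in the upper unipotent group and the norm one diagonal torus, and $k\in\prod_vK_v$. The matrix $y=\operatorname{diag}(y_i)$ is positive real, with $\prod y_i=1$ and $y_i/y_{i+1}\gg1$.

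The map $\mathfrak S\to X$ is onto with bounded fibres, and $y^{-1}x$ stays in a compact set. Haar measure is $\delta(y)^{-1}du\,dm\,d^\times y\,dk$, where $\delta(y)=\prod_{i<j}(y_i/y_j)^{[F:\mathbb Q]}$. Let $X(T)$ be the image of the part of $\mathfrak S$ where all $y_i/y_{i+1}\le T$.

For $f\in\mathcal H_S$, extend $\chi_\sigma$ by zero and put
$$\Phi=f\otimes\overline{\chi_\sigma},\qquad k_\Phi(x)=\sum_{\gamma\in G(F)}\Phi(x^{-1}\gamma x),\qquad f^\natural(\omega)=\sum_{u\in\mathcal O_S^\times}f(u)\overline{\omega(u)}.$$
The last sum, over the $S$-units, is finite. The central $\gamma$ contribute $\dim\sigma\cdot f^\natural(\omega_\sigma)$ to $k_\Phi(x)$.

**Lemma 3.2.** *For $f$ supported in a fixed compact set and $T\ge2$,*
$$\int_{X(T)}\big|k_\Phi(x)-\dim\sigma\cdot f^\natural(\omega_\sigma)\big|\,dx\ll\|f\|_\infty\dim\sigma\cdot L^{-\eta}(\log T)^{n-1}.$$

*Proof.* Let $x\in\mathfrak S$ and $\Phi(x^{-1}\gamma x)\ne0$. Then $y^{-1}\gamma y$ lies in a fixed compact subset of $G(\mathbb A)$. So $D\gamma$ is integral for a fixed integer $D$, and $\gamma_{ij}\ll y_i/y_j$ at every archimedean place. We can choose $D$ so that, in addition, $D\gamma$ is scalar modulo $\mathfrak d=\mathfrak d(x^{-1}\gamma x)$.

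If $\gamma$ is noncentral, then one of $D\gamma_{ij}$ $(i\ne j)$ or $D(\gamma_{ii}-\gamma_{11})$ is a nonzero element of $\mathfrak d$. The ideal $\mathfrak d$ has $O(R^{[F:\mathbb Q]}/\mathrm N\mathfrak d)$ nonzero elements of size at most $R$. So there are $O(\delta(y)/\mathrm N\mathfrak d)$ noncentral $\gamma$ with a given $\mathfrak d$.

By Lemma 3.1 and the divisor bound, the integrand is $O(\|f\|_\infty\dim\sigma\,L^{-\eta}\delta(y))$. Now integrate over $y$. ∎

## 4. The uniform upper bound

We first construct positive archimedean test functions with bounded support. Fix $v\mid\infty$.

**Lemma 4.1.** *For each component of $\Theta_v$ there are an irreducible representation $\kappa$ of $K_v$ and a dominant $\xi\in\mathfrak h^*$ with the following properties.*

1. *The highest weight of $\kappa$ is $O(\|\xi\|)$. The induced representations of the component contain $\kappa$, and have $\Re\nu=\xi+O(1)$ for a suitable representative $\nu$.*
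2. *If a tempered representation $\pi'$, with infinitesimal character $\nu'$, contains $\kappa$, then $\Re\nu'$ lies in the convex hull of $W\xi$, and*
$$[\pi':\kappa]\ll(1+\operatorname{dist}(\Re\nu',W\xi))^C.$$

*Proof.* We use the fact that the multiplicity of a weight in an irreducible representation is bounded polynomially in its distance from the highest weight, as it is in a Verma module.

Let $v$ be complex, with $k$ as in (2.1). Take $\kappa$ with extreme weight $k$, and let $\xi$ be the dominant rearrangement of $(k/2,-k/2)$. If $\pi'$ has discrete parameter $k'$, then $[\pi':\kappa]$ is the multiplicity of the weight $k'$ in $\kappa$. Both assertions follow.

Let $v$ be real and $l=\lfloor n/2\rfloor$. Take for $\kappa$ the lowest $O(n)$-type of the component. Its highest weight is $\bar k=(k_1,\dots,k_s,1,\dots,1,0,\dots,0)\in\mathbb Z^l$ [Vo]. Let $\xi$ have entries $\pm\bar k_i/2$, and an extra zero if $n$ is odd. This gives (1).

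Let $\pi'$ have discrete series weights $k'$, padded with zeros to length $l$. By Frobenius reciprocity, $[\pi':\kappa]$ is at most the total multiplicity in $\kappa$ of the weights $m$ with $|m_i|\ge k_i'$ for all $i$. For such a weight, let $m^+$ be the decreasing rearrangement of $(|m_i|)$. It is a weight with the same multiplicity, and
$$\sum_{i\le j}k_i'\le\sum_{i\le j}m_i^+\le\sum_{i\le j}\bar k_i\qquad(1\le j\le l).$$
These inequalities give the assertion about the convex hull. They also give $\|m^+-\bar k\|\ll\|k'-\bar k\|$. So the number of such $m$ and their multiplicities are polynomially bounded in $\|k'-\bar k\|$, which is $O(1+\operatorname{dist}(\Re\nu',W\xi))$.

For even $n$, the restriction of $\kappa$ to $SO(n)$ may have a second constituent, with $\bar k_l$ negated. If $m^+$ is one of its weights, then $2\bar k_l\le\sum_i(\bar k_i-m_i^+)$. So the same bound applies to it. ∎

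We use Arthur's multiplier theorem [Ar, Theorem III.4.2]. Let $h\in C_c^\infty(G(F_v))$ be bi-$K_v$-finite, and let $P$ be the Fourier–Laplace transform of a compactly supported $W$-invariant distribution on $\mathfrak h$. Then there is a bi-$K_v$-finite $h_P\in C_c^\infty(G(F_v))$ with
$$\pi(h_P)=P(\nu_\pi)\pi(h)$$
for all irreducible admissible $\pi$. Its support is bounded in terms of the supports of $h$ and of the distribution alone.

**Lemma 4.2.** *For each cell $B\subset\Theta_v$ there is a positive definite, bi-$K_v$-finite function $f_B\in C_c^\infty(G(F_v))$, supported in a compact set independent of $B$, such that*
$$\|f_B\|_\infty\ll\beta(\nu_B),\qquad\pi(f_B)\ge(\dim\kappa)^{-1}\mathrm{pr}_\kappa$$
*for every generic irreducible unitary $\pi$ with parameter in $B$. Here $\mathrm{pr}_\kappa$ is the projection onto the isotypic space $\pi^\kappa$.*

*Proof.* Let $\Delta=-\sum Z_i^2$, for an orthonormal basis $Z_i$ of the Lie algebra adapted to the Cartan decomposition. It is a combination of the Casimir operators of $G(F_v)$ and $K_v$. So it acts on $\pi^\kappa$ by a scalar $O(1+\|\nu_B\|^2)$.

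We can therefore choose a smooth probability density $\varphi$, with very small support, such that $\|\pi(\varphi)w-w\|\le\frac12\|w\|$ for all these $\pi$ and all $w\in\pi^\kappa$. Let $h$ be the projection of $\varphi$ to the type $\kappa$ on both sides. Then $\|\pi(h)w\|\ge\frac12\|w\|$ on $\pi^\kappa$. For every irreducible unitary $\pi'$, the operator $\pi'(h)$ has norm at most one, so
$$\|\pi'(h)\|_{HS}^2\le[\pi':\kappa]\dim\kappa.$$

Fix a smooth probability density $\alpha$ compactly supported in the dominant chamber of $\mathfrak h$, and put $\hat\alpha(z)=\int\alpha(H)e^{\langle z,H\rangle}dH$. Choose $\epsilon_0$ such that $|\hat\alpha(z)|\ge\frac12$ for $\|z\|\le\epsilon_0$. Cover the infinitesimal characters of $B$ by $O(1)$ balls of radius $\epsilon_0$, whose centres $\nu_0$ satisfy $\Re\nu_0=\xi+O(1)$. For each centre put
$$P_j(\nu)=\sum_{w\in W}\hat\alpha(w\nu-\nu_0)^j,\qquad1\le j\le|W|.$$
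These are transforms of $W$-invariant functions with uniformly bounded support.

By Newton's identities, if the first $|W|$ power sums of $|W|$ complex numbers are small, then all the numbers are small. Hence
$$\sum_j|P_j(\nu)|^2\gg1\qquad\text{for }\|\nu-\nu_0\|\le\epsilon_0.\tag{4.1}$$

Let $\pi'$ be tempered and contain $\kappa$. By Lemma 4.1, $\langle\Re(w\nu'-\nu_0),H\rangle\le O(1)$ for all $w\in W$ and $H\in\operatorname{supp}\alpha$. Integration by parts gives
$$P_j(\nu')\ll_N(1+\operatorname{dist}(\nu',W\nu_0))^{-N}$$
for every $N$. Both $[\pi':\kappa]$ and $\beta(\nu')/\beta(\nu_0)$ are polynomially bounded in this distance. The Plancherel formula therefore gives
$$\|h_{P_j}\|_2^2\le\dim\kappa\int|P_j(\nu')|^2[\pi':\kappa]\,d\mu_v(\pi')\ll\dim\kappa\cdot\beta(\nu_B).$$

Take $f_B=C(\dim\kappa)^{-1}\sum_{\nu_0,j}h_{P_j}^**h_{P_j}$. Then $\|f_B\|_\infty=f_B(1)\ll\beta(\nu_B)$, and (4.1) gives the operator inequality. ∎

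**Proof of Theorem 3.** Take the tensor product of the functions of Lemma 4.2 over $v\mid\infty$, and integrate it over $A$. This gives a positive definite $f\in\mathcal H_\infty$ with bounded support and $\|f\|_\infty\ll\beta(\nu_B)$. Let $\kappa$ now denote the tensor product of the local $K_v$-types.

Choose an orthonormal basis of each space $\pi_\infty^\kappa\otimes\pi_f^\sigma$ with $\pi\in\mathfrak F$ and $\pi_\infty\in B$. Let $\phi_1,\dots,\phi_N$ be all the resulting cusp forms. Then
$$N\ge\dim\kappa\dim\sigma\sum_{\pi_\infty\in B}[\pi_f:\sigma].$$
On $L^2(X)$, the operator $\dim\kappa\dim\sigma\cdot R(\Phi)$ dominates the projection onto their span. Both operators have continuous kernels, so
$$\sum_i|\phi_i(x)|^2\le\dim\kappa\dim\sigma\cdot k_\Phi(x).\tag{4.2}$$

We claim that each of these forms $\phi$ has at least half its $L^2$-mass in $X(T)$, where $T=CL(2+\|\nu_B\|)$.

Suppose that $x\in\mathfrak S$ has $y_j/y_{j+1}>T$. Let $U$ be the abelian unipotent radical of the corresponding maximal parabolic subgroup. The form $\phi$ is invariant under the elements of $K_f(\mathfrak n)$ of determinant one. So $u\mapsto\phi(ux)$ is a function on the torus $U(F_\infty)/U(DL\mathcal O)$, for a fixed integer $D$. It has mean zero by cuspidality.

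On the Lie algebra of $U(F_\infty)$, the map $\mathrm{Ad}(x_\infty^{-1})$ has norm $O(1/T)$. Poincaré's inequality on the torus gives
$$\int_{U(F)\backslash U(\mathbb A)}|\phi(ux)|^2du\ll\frac{L^2}{T^2}\int_{U(F)\backslash U(\mathbb A)}\sum_i|Z_i\phi(ux)|^2du.$$
Integrate over the part of $\mathfrak S$ where $y_j/y_{j+1}>T$. The integrals over $u$ are absorbed by the unipotent coordinate of $\mathfrak S$. Since $\mathfrak S\to X$ has bounded fibres, summing over $j$ gives
$$\int_{X\setminus X(T)}|\phi|^2\ll\frac{L^2}{T^2}\langle\Delta\phi,\phi\rangle\ll\frac{L^2(1+\|\nu_B\|^2)}{T^2}.$$
This proves the claim.

Integrating (4.2) now gives $\sum[\pi_f:\sigma]\le2\int_{X(T)}k_\Phi$. Lemma 3.2 completes the proof. ∎

## 5. The cuspidal trace

**Proposition 5.1.** *Fix $S$ and $f\in\mathcal H_S$. For every irreducible smooth representation $\sigma$ of $K^S$,*
$$\sum_{\pi\in\mathfrak F}\hat f(\pi_S)[\pi^S:\sigma]=\dim\sigma\left(\operatorname{vol}(X)f^\natural(\omega_\sigma)+O_f(L_\sigma^{-\eta})\right).$$
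*For $n=1$ there is no error term.*

*Proof.* For $n=1$ this is Poisson summation, so let $n\ge2$. The left side is the cuspidal trace of $\Phi$.

Multiplying $\Phi$ by a Hecke character of the determinant changes neither this trace nor the central terms. By §2.4, we may therefore assume that $\sigma$ is trivial on $K^S(\mathfrak n)$. The function $f$ then varies, but it keeps fixed support, fixed level, bounded derivatives, and $K_\infty$-types in a fixed finite set $\mathcal F$. All estimates below are uniform over such $f$. The function $\Phi$ is now bi-invariant under $K_f(\mathfrak m)$, for an ideal with $\mathrm N\mathfrak m\ll L$.

**Geometric side.** Let $J^t(\Phi)$ be Arthur's distribution with truncation parameter $t\rho^\vee$. It is a polynomial in $t$ of degree at most $n-1$, and the trace formula expands $J^0(\Phi)$. Finis and Lapid [FL1] prove that, for $t$ larger than a constant,
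$$J^t(\Phi)-\int_{X_t}k_\Phi(x)\,dx\ll\mathrm N\mathfrak m^C\,\|\Phi\|\,e^{-t/2}.$$
Here $\|\Phi\|$ is a fixed archimedean $L^1$-Sobolev norm, so $\|\Phi\|\ll\dim\sigma$. The set $X_t$ is Arthur's truncated domain, which satisfies $X(e^{t/C})\subset X_t\subset X(e^{Ct})$.

For a large constant $C_1$ and $C_1\log2L\le t\le2C_1\log2L$, Lemma 3.2 therefore gives
$$J^t(\Phi)-\dim\sigma\operatorname{vol}(X)f^\natural(\omega_\sigma)\ll L^{-\eta}\dim\sigma.$$
By Lagrange interpolation, the same bound holds at $t=0$.

**Spectral side.** By [FLM1] (see [FLM2, §4]), $J^0(\Phi)$ is the discrete trace plus a fixed finite linear combination of integrals
$$\int\operatorname{tr}\big(\mathcal D(\lambda)\,M(P,s)\,\rho(P,\lambda,\Phi)\big)\,d\lambda.\tag{5.1}$$
Here $P$ is a proper parabolic subgroup with Levi factor $M$, and $\lambda$ runs over a subspace of $i\mathfrak a_M^*$. The representation $\rho(P,\lambda)$ is the sum of the induced representations $I(\pi,\lambda)$, over the discrete automorphic representations $\pi$ of $M$ trivial on $A_M$. The operator $M(P,s)$ is unitary and commutes with $\rho(P,\lambda)$. The operator $\mathcal D(\lambda)$ is a product of rank one intertwining operators and their first derivatives, and preserves each $I(\pi)$.

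The properties (TWN) and (BD) hold for $\mathrm{GL}_n$ and give the following bound [FLM2, §§5 and 7]. There is $k$ such that, for all $\pi$, $\mathfrak m$ and $\varepsilon>0$,
$$\int\big\|\mathcal D(\lambda)|_{I(\pi)^{\mathcal F,K_f(\mathfrak m)}}\big\|(1+\|\lambda\|)^{-k}d\lambda\ll_{\mathcal F,\varepsilon}(1+\|\nu_\pi\|)^k\,\mathrm N\mathfrak m^\varepsilon.$$
The norm is the operator norm.

Let $\tilde\sigma$ be the following representation of $K_f$: tensor $\sigma$ with the regular representation of the finite quotient of $\prod_{v\in S,\,v<\infty}K_v$ given by the level of $f$. The $\mathcal F$-isotypic part of $I(\pi_\infty)$ has bounded dimension. Applying elements of the centre of the enveloping algebra to $f$, we get, for every $N$, the trace norm bound
$$\|I(\pi,\lambda)(\Phi)\|_1\ll_N(1+\|\lambda\|+\|\nu_\pi\|)^{-N}\dim\operatorname{Hom}_{K_f}(\tilde\sigma,I(\pi_f)).$$
Thus the terms (5.1) and the residual trace are bounded by
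$$L^\varepsilon\sum_{M,\pi}(1+\|\nu_\pi\|)^{-N}\dim\operatorname{Hom}_{K_f}(\tilde\sigma,I(\pi_f)),\tag{5.2}$$
where the cuspidal representations of $G$ itself are omitted.

By [MW], each $\pi$ here is determined by a cuspidal representation $\pi'$ of a proper standard Levi subgroup $M'$ of $G$. It is a quotient of the representation induced from a bounded real twist of $\pi'$. Let $U'$ be the corresponding unipotent radical in $G$. Frobenius reciprocity bounds the dimension in (5.2) by
$$\dim\operatorname{Hom}_{K_f\cap M'}(\tilde\sigma^{U'\cap K_f},\pi_f').$$
Decompose $\tilde\sigma^{U'\cap K_f}$ into irreducibles, and apply Theorem 3 to each block of $M'$. For large $N$, this and (3.1) show that (5.2) is
$$\ll L^\varepsilon\sum_{U'}\dim\tilde\sigma^{U'\cap K_f}\ll L^{-\eta}\dim\sigma.\qquad∎$$

## 6. Plancherel volumes

### 6.1. Local convergence

Let $\Psi$ consist of the weights of $r$ and the roots. A *flat* is a nonzero subspace $E\subset\mathbb Q^n$ cut out by a subset of $\Psi$. Let $e(E)$ count the elements of $\Psi_r$ that are nonzero on $E$, and let $d(E)$ count the positive roots that are nonzero on $E$. Since $r$ is faithful, $e(E)>0$. Put
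$$a_0=\max_E\frac{1+\dim E+d(E)}{e(E)},\qquad s_0=a_0-\frac1{2\dim r}.$$
Then $s_0>0$, and every flat satisfies
$$\dim E+d(E)-s_0e(E)\le-\tfrac12.\tag{6.1}$$

Let $k=F_v$, and put $q=2$ if $v$ is archimedean. Extend the normalized absolute value of $k$ to a finite extension $k'$. For a scalar or vector $x$, put $\langle x\rangle=\max(1,\max_i|x_i|)$. Let $\mathfrak t\subset k'^n$ be a $k$-subspace with $\mathfrak t\otimes_kk'=k'^n$. Give it the Haar measure $|dx_1\wedge\dots\wedge dx_n|$.

**Lemma 6.1.** *With $C$ independent of $v$, $k'$ and $\mathfrak t$,*
$$\int_{\mathfrak t}\langle x\rangle^{1/3}\prod_{i<j}\langle x_i-x_j\rangle\prod_{\psi\in\Psi_r}\langle\psi(x)\rangle^{-s_0}\,dx\le q^C.$$

*Proof.* Partition $\mathfrak t$ according to the integers $t_\psi=\lceil\log_q\langle\psi(x)\rangle\rceil$, $\psi\in\Psi$. Fix a nonempty piece, put $t=\max t_\psi$, and let
$$E_j=\bigcap_{t_\psi<j}\ker\psi\qquad(j\ge1).$$
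Choose a basis $\psi_1,\dots,\psi_n$ from $\Psi$ greedily, in order of increasing $t_\psi$. Then $\sum_it_{\psi_i}=\sum_j\dim E_j$. Any $n$ vectors in the set $\{x\in\mathfrak t:|\psi_i(x)|\le q^{t_{\psi_i}}\ \forall i\}$ have determinant at most $q^{O(1)+\sum\dim E_j}$. The same bound therefore holds for the volume of the piece.

If $\psi$ is nonzero on $E_j$, then $t_\psi\ge j$. If $\psi$ vanishes on $E_j$, it is a rational combination of the $\psi'$ with $t_{\psi'}<j$, so $t_\psi\le j+O(1)$. Hence
$$t_\psi=\#\{j:\psi|_{E_j}\ne0\}+O(1).$$
In particular, $t+O(1)$ of the $E_j$ are nonzero. By (6.1), the piece contributes at most $q^{O(1)+t/3-t/2}$. There are polynomially many pieces for each $t$, and the lemma follows. ∎

**Corollary 6.2.** *For archimedean $v$,*
$$\sum_{B\subset\Theta_v}\beta(\nu_B)\log^{n-1}(2+\|\nu_B\|)\,c(B)^{-s_0}<\infty,$$
*where $c(B)$ is the conductor at any point of the cell $B$. For finite $v$, uniformly in $v$,*
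$$\sum_\tau q^{d(\tau)}c(\tau)^{-s_0+\eta}\le q^C.$$

*Proof.* By (2.1), the archimedean sum is bounded by finitely many integrals of Lemma 6.1. Take $\mathfrak t=\mathbb C^n$ for complex $v$. For real $v$, take the spaces of vectors $(z_1,\bar z_1,\dots,z_s,\bar z_s,x_{2s+1},\dots,x_n)$ with real $x_i$.

Let $v$ be finite. The restriction $\tau|_I$ extends to a Galois representation with finite image. By Jordan's theorem, it becomes a sum of characters over an extension of bounded degree. Let $k'$ be the compositum of all extensions of $k$ up to that degree. Then $k'/k$ is Galois, and its degree and different exponent are bounded independently of $v$.

We obtain characters $\chi_1,\dots,\chi_n$ of $k'^\times$, permuted by $\operatorname{Gal}(k'/k)$. Choose a compatible action on the indices. Let $\mathbf e$ be an additive character of $k$ of conductor $\mathfrak p$, and write
$$\chi_i(\exp y)=\mathbf e(\operatorname{Tr}_{k'/k}x_iy)\qquad(|y|\le q^{-C}).$$
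The $x_i\in k'$ are determined up to errors of size $q^{O(1)}$. After averaging over the Galois group and increasing $C$, we may assume that $x$ lies in
$$\mathfrak t=\{x\in k'^n:\gamma x_i=x_{\gamma i}\text{ for all }\gamma,i\}.$$
There are $O(1)$ such spaces. Each is a $k$-form of $k'^n$ whose unit ball has volume $q^{O(1)}$.

Restriction to $k'$ multiplies conductor exponents by the ramification index, up to $O(1)$. Thus
$$c(\tau)=q^{O(1)}\prod_{\psi\in\Psi_r}\langle\psi(x)\rangle,\qquad q^{d(\tau)}=q^{O(1)}\prod_{i<j}\langle x_i-x_j\rangle.$$
If $x$ lies in a given ball of radius one, there are $q^{O(1)}$ choices for the restrictions of the $\chi_i$ to the units. Each choice comes from $O(1)$ types, by Frobenius reciprocity. Apply Lemma 6.1 and take $\eta=1/(3\dim r)$. ∎

We may now fix an integer $R$ such that, for all finite $v$,
$$\sum_{e(\tau)>R}q^{d(\tau)}c(\tau)^{-s_0}\le q^{-2}.\tag{6.2}$$
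The remaining types have depth at most $R$, since $r$ is faithful.

### 6.2. Strata and the exponents

We sort the types of depth at most $R$ into finitely many families that are independent of $v$. Put $h=n!$. The families are indexed by three pieces of data.

**Shapes.** A *shape* is a multiset of pairs $(k_i,U_i)$, $1\le i\le l$, listed in a fixed order. Here $k_i\ge1$, each $U_i$ is a representation of $\mathrm{SL}_2(\mathbb C)$ of dimension $m_i\ge1$, and $\sum k_im_i=n$. Put
$$J=\{(i,j):j\in\mathbb Z/k_i\},\qquad\mathbb C^n=\bigoplus_{(i,j)\in J}U_{ij},\qquad U_{ij}=U_i.$$
Let $w$ be the permutation $(i,j)\mapsto(i,j+1)$. Let $\Gamma$ be the group generated by the rotations of the individual cycles and the interchanges of cycles with equal $(k_i,U_i)$. Let $\Psi_J\subset\mathbb Z^J$ be the set of weights of the block scalar torus in $r\oplus\mathrm{Ad}$.

**Depths.** A *depth function* is a $w$-invariant map $t:\Psi_J\to\frac1h\mathbb Z\cap[0,R]$. For $s\in\frac1h\mathbb Z_{>0}$, put
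$$\Lambda_s=\{\lambda\in\mathbb Z^J:\psi(\lambda)=0\text{ if }t(\psi)<s\},\qquad\ell(t)=\sum_s\dim\ker\big(w-e^{2\pi is}\,\big|\,\Lambda_s\otimes\mathbb C\big).$$
Call $t$ *sharp* if $\ell(t')<\ell(t)$ for every other depth function $t'\le t$.

**Layers.** For each $\psi$ with $t(\psi)=0$, define the character $\bar\psi(z)=\prod_{i,j}z_i^{h\psi_{ij}/k_i}$ of $(\mathbb C^\times)^l$. A *layer* $Y$ is a connected component of an intersection of kernels of these characters, the empty intersection included. Let $Y^\circ$ be the complement in $Y$ of the smaller layers. The sets $Y^\circ$ are connected and partition the torus. On $Y^\circ$, each $\bar\psi$ is either identically $1$ or never $1$.

A *labelled stratum* consists of a shape, a sharp $t$ and a layer $Y$, subject to one condition:

$(*)$ If $t$ vanishes on the difference of two distinct coordinates $(i,j)$ and $(i',j')$, then $z_i\ne z_{i'}$ on $Y^\circ$. In particular $i\neq i'$.

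A *stratum* $\Sigma$ is a $\Gamma$-orbit of labelled strata. Put $\dim\Sigma=\ell(t)+\dim Y$.

**Relation with types.** Let $p$ be large. Write $I=P\rtimes\overline{\langle\iota\rangle}$, where $P$ is wild inertia. Choose a Frobenius lift $\varphi$ with $\varphi\iota\varphi^{-1}=\iota^q$.

Let $\mathcal W$ be the group of characters of $P$ fixed by $\iota^h$, and let $\breve k=k^{\rm ur}(\varpi^{1/h})$. Apply class field theory to the finite subextensions, and write their characters on principal units as $u\mapsto\mathbf e(\operatorname{Tr}(x\log u))$. This identifies $\mathcal W$ with $\breve k/\mathcal O_{\breve k}$. The identification is Galois equivariant, and depth corresponds to order of pole.

Fix a shape. Take $x\in\mathcal W^J$ with $x_{i,j+1}=\iota x_{ij}$, and $z\in(\mathbb C^\times)^l$ of finite order prime to $p$. Define a representation $\tau(x,z)$ of $I\times\mathrm{SL}_2(\mathbb C)$ as follows. The group $P$ acts on $U_{ij}$ by $x_{ij}$. The element $\iota$ acts by $g=yw$, where $y$ is a scalar $y_i$ on the $i$-th cycle and $y_i^{k_i}=z_i$.

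Since $p>n$, an irreducible representation of $I$ of dimension $k_i\le n$ restricts to a sum of characters on $P$. By Clifford theory, it is determined by an $\iota$-orbit of $k_i$ distinct characters and by the scalar through which $\iota^{k_i}$ acts.

Decomposing into $I$-isotypic parts, we see that every $n$-dimensional representation of $I\times\mathrm{SL}_2(\mathbb C)$ is some $\tau(x,z)$ in which the pairs $(x_{ij},z_i)$ are distinct. The shape is unique, and the possible $(x,z)$ form one free $\Gamma$-orbit.

Let $\mathcal M_t$ be the $\mathcal O_{k^{\rm ur}}$-module of those $x$ for which each $\psi(x)$ has depth at most $t(\psi)$. It has length $\ell(t)$, for the following reason. For large $p$, the $\mathbb Z_p$-span of every subset of $\Psi_J$ is saturated. So the depth conditions alone define $\sum_s\Lambda_s\otimes\mathcal W_{\le s}$, where $\mathcal W_{\le s}$ is the part of depth at most $s$. Its graded pieces are $\Lambda_s\otimes\overline{\mathbb F}_q$, with $\iota$ acting on the second factor by a root of unity of the same order as $e^{2\pi is}$. The relation $x_{i,j+1}=\iota x_{ij}$ takes invariants under a group of order prime to $p$, which is an exact operation.

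It follows that the exact depth function $t$ of any $x$ of depth at most $R$ is sharp. If $z\in Y^\circ$, distinctness of the pairs $(x_{ij},z_i)$ is equivalent to $(*)$. Hence every type of depth at most $R$ lies in a unique stratum.

Put $V_0=\bigoplus_{t(\psi)=0}V_\psi$, and let $N$ be the monodromy operator. Then
$$e(\tau)=\sum_\psi t(\psi)\dim V_\psi+\dim V-\dim(V_0^{g}\cap\ker N).$$
A weight $\psi$ contributes to $V_0^g$ only if $\psi(y)^h=\bar\psi(z)=1$. So this expression is locally constant, hence constant, on $Y^\circ$. The same applies to $\mathrm{Ad}$. We obtain numbers $e(\Sigma)$ and $d(\Sigma)$ that are independent of $v$.

Conjugation by $\varphi$ acts on the data by
$$\mathrm{Fr}(x,z)=\big((\varphi^{-1}x_{i,qj})_{i,j},\ z^q\big).$$
Let $M$ be an even multiple of $h$ and of the orders of all the component groups that occur in the definition of layers. The maps $(i,j)\mapsto(i,qj)$ and $Y\mapsto Y^q$ define an action of $q\in(\mathbb Z/M)^\times$ on labelled strata, and hence on strata. Frobenius takes $\Sigma$ to $q\Sigma$.

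**Definition.** Put
$$a=\max_{e(\Sigma)>0}\frac{1+\dim\Sigma+d(\Sigma)}{e(\Sigma)}.$$
Call $\Sigma$ *extremal* if it attains the maximum. Let $b$ be the number of orbits of $\operatorname{Gal}(F(\zeta_M)/F)$ on the extremal strata. Let $b_0\le b$ be the number of these orbits with $d(\Sigma)=0$.

A flat $E$ gives a stratum with all $k_i=1$, trivial $\mathrm{SL}_2$-action, $t=0$ and $Y=\exp E_{\mathbb C}$. Its invariants are $\dim E$, $d(E)$ and $e(E)$. Thus $a\ge a_0>s_0$.

**Lemma 6.3.** *Fix $u\in F^\times$ and a stratum $\Sigma$. For almost all $v$,*
$$\sum_{\tau\in\Sigma}\omega_\tau(u)=q^{\dim\Sigma}\big(\vartheta_{\Sigma,u}(v)+O(q^{-1})\big).$$
*Here $\vartheta_{\Sigma,u}(v)$ depends only on the Frobenius class of $v$ in $F(\zeta_M,u^{1/M})/F$, and*
$$|\vartheta_{\Sigma,u}(v)|\le\vartheta_{\Sigma,1}(v)=\mathbf 1_{q\Sigma=\Sigma}.$$

*Proof.* Types are the isomorphism classes fixed by Frobenius. So the sum is $|\Gamma|^{-1}$ times the sum over all $\gamma\in\Gamma$ and all data in $\Sigma$ with $\mathrm{Fr}(x,z)=\gamma(x,z)$. It is empty unless $q\Sigma=\Sigma$. In that case, exactly $|\Gamma|$ pairs $((t,Y),\gamma)$ with $(t,Y)\in\Sigma$ satisfy $q(t,Y)=\gamma(t,Y)$. Fix one of them.

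By Lang's theorem, the semilinear map $\gamma^{-1}\mathrm{Fr}$ has $q^{\ell(t)}$ fixed points in $\mathcal M_t$.

Write $Y=\exp2\pi i(\theta_0+E_{\mathbb C})$, with $E\subset\mathbb Q^l$ and $M\theta_0\in\mathbb Z^l$. The solutions of $z^q=\gamma z$ in $Y$ are
$$z=\exp2\pi i(q-\gamma)^{-1}\lambda,\qquad\lambda\in\mathbb Z^l\cap\big((q-\gamma)\theta_0+E\big).\tag{6.3}$$
There are $\det(q-\gamma\,|\,E)=q^{\dim Y}(1+O(q^{-1}))$ of them, all of order prime to $p$.

The same counts show that the solutions with a smaller depth function, or in a smaller layer, form a proportion $O(q^{-1})$. It therefore suffices to show that the average of $\omega_\tau(u)$ over all solutions in $\mathcal M_t\times Y$ depends only on the Frobenius class.

Under reciprocity, $\iota$ maps to a root of unity $\zeta\in\mathcal O_v^\times$ of order $q-1$. Any such root can be obtained by a choice of $\iota$. Write $u=\zeta^ju_1$ with $u_1\equiv1\bmod\mathfrak p$. Then
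$$\omega_\tau(u)=(\pm D(z))^j\cdot\Big(\sum_{i,j'}m_ix_{ij'}\Big)(u_1),\qquad D(z)=\prod_iz_i^{m_i}=\exp\frac{2\pi i\sum m_i\lambda_i}{q-1}.$$
The sign depends only on the shape. There are three cases.

*Case 1: $u$ has finite order $o$.* Then $u_1=1$, and we may take $j=(q-1)/o$. By (6.3), the average depends only on $q\bmod Mo$, which the Frobenius class determines.

*Case 2: $u$ has infinite order and $D$ is nonconstant on $Y$.* The form $\sum m_i\lambda_i$ maps $\mathbb Z^l\cap E$ onto $k_0\mathbb Z$, for some $k_0\ge1$. The sum over $z$ vanishes unless $u^{k_0}\equiv1\bmod\mathfrak p$. So it vanishes for almost all $v$.

*Case 3: $u$ has infinite order and $D$ is constant on $Y$.* For $\lambda'\in\Lambda_s$, the $w$-average of $\lambda'$ is killed by every $\psi$ with $t(\psi)=0$. Hence $(\sum_{j'}\lambda'_{ij'})_i$ lies in $E$, and so $\sum m_i\lambda'_{ij'}=0$. The wild factor of $\omega_\tau(u)$ is therefore trivial on $\mathcal M_t$.

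The constant $\pm D(Y)$ has order dividing $M'=\gcd(M,q-1)$. We may choose $\iota$ so that $j\equiv\gcd(j,M')\bmod M'$. This gcd is the largest divisor $m'$ of $M'$ for which $u$ is an $m'$-th power modulo $\mathfrak p$. The Frobenius class determines it. ∎

### 6.3. Summation over global types

Put $\mathcal V(Q)=Q^a(\log2Q)^{b-1}$. For $u\in\mathcal O_S^\times$, let
$$Z^S(s,u)=\sum_\tau m(\tau)\overline{\omega_\tau(u)}c(\tau)^{-s},$$
the sum being over global types.

**Proposition 6.4.** *As $Q\to\infty$, the following hold.*

1. *We have $\sum_{c(\tau)\le Q}m(\tau)\overline{\omega_\tau(u)}=(C_S(u)+o(1))\mathcal V(Q)$, where*
$$C_S(u)=\frac{\lim_{s\to a^+}(s-a)^bZ^S(s,u)}{a\,(b-1)!},\qquad C_S(1)>0.$$
2. *We have $\sum_{c(\tau)\le Q}\dim\sigma(\tau)\ll\mathcal V(Q)$.*
3. *Suppose $b_0<b$. Let $\mathcal E(\tau)=\prod_v\mathcal E(\tau_v)$, where $\mathcal E(\tau_v)=1$ for scalar $\tau_v$ and $0\le\mathcal E(\tau_v)\ll q^{d(\tau_v)-\eta}$ otherwise. Then $\sum_{c(\tau)\le Q}\mathcal E(\tau)=o(\mathcal V(Q))$.*
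4. *Suppose $b_0=b$. Let $c'(\tau)$ be the product of the $c(\tau_v)$ over the nonscalar $\tau_v$. For small $\eta$, (2) remains true with the extra weight $c'(\tau)^\eta$.*

*Proof.* Each of the Dirichlet series involved is an Euler product. By Corollary 6.2, its local factors are holomorphic for $\Re s>a-\eta$. By (2.2), (2.4), (6.2) and Lemma 6.3, almost all of them are equal there to
$$1+\sum_{\Sigma\text{ extremal}}\vartheta_\Sigma(v)\,q^{-1-e(\Sigma)(s-a)}+O(q^{-1-\eta}).$$
In (1), $\vartheta_\Sigma=\overline{\vartheta_{\Sigma,u}}$. In (2) and (4), $\vartheta_\Sigma=\vartheta_{\Sigma,1}$. In (3), $\vartheta_\Sigma=\vartheta_{\Sigma,1}\mathbf 1_{d(\Sigma)=0}$.

Expand these class functions in irreducible characters. Artin $L$-functions have no zeros or poles on $\Re s\ge1$, except for the pole of $\zeta_F$. So each series equals $(s-a)^{-b'}H(s)$, with $H$ holomorphic on $\Re s\ge a$. Here $b'$ is the sum of the mean values of the $\vartheta_\Sigma$. If the coefficients are nonnegative, then $H(a)>0$.

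By Burnside's lemma, $b'=b$ in (2), in (4), and in (1) for $u=1$. In (3), $b'=b_0$. For general $u$ we have $|b'|\le b$, so either $b'=b$ or $\Re b'<b$.

Delange's Tauberian theorem [De] applies to a Dirichlet series with nonnegative coefficients of the form $(s-a)^{-b}H(s)$, with $H(a)\neq0$, plus finitely many similar terms whose exponents have real part less than $b$. It shows that the partial sums are asymptotic to $H(a)\mathcal V(Q)/(a(b-1)!)$.

This gives (2), (4) and the case $u=1$. For the other cases, apply it to $2Z^S(s,1)$ plus the series formed from the real, or imaginary, parts of the coefficients in question. ∎

## 7. Counting cusp forms

For a cell $B\subset\Theta_S$ with types $\tau_v$ at the finite places of $S$, put
$$\beta^+(B)=\beta(\nu_B)\log^{n-1}(2+\|\nu_B\|)\prod_{v\in S,\ v<\infty}\dim\sigma(\tau_v).$$
Theorem 3 gives
$$\#\{\pi\in\mathfrak F:\pi_S\in B,\ \pi^S\text{ has type }\tau\}\ll\beta^+(B)\dim\sigma(\tau).\tag{7.1}$$
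For admissible $c_S$, Corollary 6.2 gives
$$\sum_B\beta^+(B)c_S(B)^{-a}<\infty.\tag{7.2}$$
By (7.1) and Proposition 6.4(2),
$$\#\{\pi\in\mathfrak F:\pi_S\in B,\ c_S(\pi_S)c(\pi^S)\le Q\}\ll\beta^+(B)c_S(B)^{-a}\mathcal V(Q).\tag{7.3}$$

**Proposition 7.1.** *Suppose that $n=1$ or $b_0<b$. There is a nonzero positive Radon measure $\rho_S$ on $\Theta_S$ such that, for every admissible $c_S$ and every bounded continuous $g$,*
$$\frac1{\mathcal V(Q)}\sum_{c_S(\pi_S)c(\pi^S)\le Q}g(\pi_S)\longrightarrow\int g\,c_S^{-a}\,d\rho_S.$$
*The integral converges absolutely. If $C_S(u)=0$ for all $u\ne1$, then $\rho_S=\operatorname{vol}(X)C_S(1)\mu_S$.*

*Proof.* Put
$$\rho_Q=\mathcal V(Q)^{-1}\sum_{\pi\in\mathfrak F,\ c(\pi^S)\le Q}\delta_{\pi_S}.$$
By (7.1) and Proposition 6.4(2), $\rho_Q(B)\ll\beta^+(B)$ uniformly in $Q\ge1$.

Let $f\in\mathcal H_S$. By (2.3), (2.4) and Proposition 5.1,
$$\sum_{\pi^S\text{ of type }\tau}\hat f(\pi_S)=\operatorname{vol}(X)m(\tau)f^\natural(\omega_\tau)+O_f(\mathcal E(\tau)),$$
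where
$$\mathcal E(\tau)=\prod_{v\notin S}\ \sum_{\tau'\preceq\tau_v}|n_{\tau_v\tau'}|\dim\sigma(\tau')\,L_{\sigma(\tau')}^{-\eta}.$$
For $n=1$ the error is absent.

The local factor of $\mathcal E$ is $1$ for scalar $\tau_v$. Otherwise it is $O(q^{d(\tau_v)-\eta})$, because $L_{\sigma(\tau_v)}\ge q$ and $d(\tau')\le d(\tau_v)-1$ for $\tau'\prec\tau_v$. Parts (1) and (3) of Proposition 6.4 now give
$$\rho_Q(\hat f)\longrightarrow\operatorname{vol}(X)\sum_{u\in\mathcal O_S^\times}C_S(u)f(u).\tag{7.4}$$

We pass to continuous functions by a density argument of the kind introduced by Delorme and Sauvageot; see [Sa]. Let $g\in C_c(\Theta_S)$. By (PW), some $\hat f_0\ge0$ is positive on the support of $g$. By Stone–Weierstrass, for every $\epsilon>0$ there is $f_1$ with
$$|g-\hat f_0\hat f_1|\le\epsilon\hat f_0.$$
The product $\hat f_0\hat f_1$ is again a transform, so (7.4) shows that $\rho_Q(g)$ converges. The limits define a measure $\rho_S$ with $\rho_S(B)\ll\beta^+(B)$.

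By the uniform cell bounds and rapid decay, $\rho_S(\hat f)$ equals the right side of (7.4). Since $\mathcal O_S^\times$ is discrete in $G(F_S)/A$ and $C_S(1)>0$, this is nonzero for some $f$. So $\rho_S\ne0$. If only $u=1$ contributes, Plancherel inversion and the same approximation identify $\rho_S$ with $\operatorname{vol}(X)C_S(1)\mu_S$.

It remains to prove the stated limit. By (7.2) and (7.3), we may assume that $g\ge0$ has compact support. By a partition of unity, we may also assume that $c_0\le c_S\le(1+\epsilon)c_0$ on that support. The normalized sum then lies between
$$\frac{\mathcal V(Q')}{\mathcal V(Q)}\rho_{Q'}(g)\qquad\text{at}\quad Q'=\frac Q{(1+\epsilon)c_0}\quad\text{and at}\quad Q'=\frac Q{c_0}.$$
Let $Q\to\infty$, sum over the partition, and let $\epsilon\to0$. ∎

### Proof of Theorem 1

Let $K_1(\mathfrak p^k)\subset K_v$ be the subgroup whose last row is congruent to $(0,\dots,0,1)$. For generic $\pi_v$, newform theory [JPSS, Re] gives
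$$\sum_{k\ge0}\dim\pi_v^{K_1(\mathfrak p^k)}q^{-ks}=\zeta_v(s)^n\,c(\pi_v)^{-s}.$$
By Plancherel inversion, the local factor of $Z^S(s,u)$ is therefore
$$\zeta_v(s)^{-n}\sum_{k\ge0}[K_v:K_1(\mathfrak p^k)]\,\mathbf 1_{u\equiv1\ (\mathfrak p^k)}\,q^{-ks}.$$
For $u=1$ this is $\zeta_v(s-n)\zeta_v(s)^{-n-1}$, as in [BM]. Thus $a=n+1$ and $b=1$. When $S$ consists of the archimedean places,
$$C_S(1)=\frac1{n+1}\,\frac{\operatorname{Res}_{s=1}\zeta_F(s)}{\zeta_F(n+1)^{n+1}}.$$
For $u\ne1$, almost all local factors equal $\zeta_v(s)^{-n}$. So $C_S(u)=0$ for every $S$.

The Euler product over scalar types is $\zeta_F(ns-1)\zeta_F(ns)^{-2}$. For $n\ge2$ it converges at $s=n+1$, so $b_0=0$. Proposition 7.1 now gives both assertions. ∎

### Proof of Theorem 2

The assertion about the Euler product was established in the proof of Proposition 6.4. If $n=1$ or $b_0<b$, the asymptotic is Proposition 7.1 with $g=1$.

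Suppose that $n\ge2$ and $b_0=b$. Partition $\mathfrak F$ into classes under twisting by Hecke characters trivial on $A$. Each $\pi$ has finitely many self-twists, since these have order dividing $n$ and are unramified wherever $\pi$ is.

**One twist class.** Fix $\pi$, and let $S$ contain its ramified places. Let $r_Z$ be the restriction of $r$ to the centre. Then
$$c(\pi\otimes\chi)=c(\pi_S\otimes\chi_S)\prod_{v\notin S}c(r_Z\circ\chi_v).$$
The first factor is an admissible function for $(\mathrm{GL}_1,r_Z)$. Indeed, tensoring a local character with a fixed representation of dimension $k$ raises its conductor to the power $k$, up to a bounded factor.

The Euler product attached to $(\mathrm{GL}_1,r_Z)$ is our product over scalar types. It has abscissa $a$ and a pole there of order $b_0=b$. By Proposition 7.1 for $\mathrm{GL}_1$, the twist class of $\pi$ contributes $(C_\pi+o(1))\mathcal V(Q)$ to $N_r(Q)$, with $C_\pi>0$.

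**The sum over classes.** Let $S$ be the set of archimedean places, and let $\epsilon>0$. By (7.1)–(7.3) and Proposition 6.4(4), there are a finite set of cells and a number $R'$ with the following property. All but $\epsilon\mathcal V(Q)$ of the $\pi$ with $c(\pi)\le Q$ have $\pi_\infty$ in these cells, and have a type $\tau$ with $c'(\tau)\le R'$.

Such $\pi$ lie in finitely many twist classes, independently of $Q$. To see this, use §2.4 to twist away the scalar local types without changing the others. This leaves finitely many global types and finitely many cells, and (7.1) applies.

It follows that
$$\frac{N_r(Q)}{\mathcal V(Q)}\longrightarrow C_r=\sum_{[\pi]}C_\pi,$$
where the sum is over twist classes. The sum is finite by (7.2) and (7.3). It is positive because $\mathfrak F$ is nonempty by Theorem 1.

Finally, suppose that $r$ is not faithful. Its kernel then contains a scalar of some prime order $\ell$. Twisting a fixed $\pi$ by the infinitely many Hecke characters of order $\ell$ gives infinitely many cuspidal representations with the same conductor. ∎
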